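\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{mdframed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{invariant}{Invariant}

\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pos}{\mathrm{Pos}}
\newcommand{\Cand}{\mathrm{Cand}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\avg}{\mathrm{avg}}
\newcommand{\used}{\textnormal{\texttt{used}}}
\newcommand{\weight}{\textnormal{\texttt{weight}}}
\newcommand{\load}{\textnormal{\texttt{load}}}

\title{Deterministic Streaming and Online Edge Coloring\\ with $(1+o(1))\Delta$ Colors in Almost-Linear Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
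\maketitle

\begin{abstract}
The edges of an $n$-vertex graph of maximum degree $\Delta$ can be colored with $\Delta+1$ colors once all of them have been stored. How close can a \emph{deterministic} algorithm come to this bound if it sees each edge once, in adversarial order, and has memory for little more than the vertices?

\smallskip

We show that it can come within a factor of $1+o(1)$. We give a deterministic polynomial-time one-pass algorithm that uses $(1+o(1))\Delta+1$ colors and $n^{1+o(1)}$ space. For this number of colors, no published algorithm, deterministic or randomized, saves a polynomial factor over storing the graph.

\smallskip

Our method also works online, where each edge must be colored on arrival. For $\Delta=\omega(\log n)$ it gives a deterministic online $(1+o(1))\Delta$-coloring with $n^{1+o(1)}$ memory, in exponential time. With $\Ot(n)$ memory and polynomial time, it colors any multigraph online with $O(\Delta^{1+\delta})$ colors, for every constant $\delta>0$. This improves the deterministic bound of $\Ot(\Delta^{4/3+\delta})$ of Chechik, Chen, and Zhang (ICALP'25).
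\end{abstract}

\section{Introduction}\label{sec:intro}

An \emph{edge coloring} assigns colors to the edges of a graph so that edges with a common endpoint get different colors. At least $\Delta$ colors are needed, and by Vizing's theorem~\cite{Vizing64} $\Delta+1$ are enough for simple graphs. The problem becomes much harder when the graph is too large to store. In the \emph{W-streaming} model the edges arrive one at a time, and the algorithm writes their colors to an output stream that it cannot read back. It must then avoid colors that it no longer remembers using.

Behnezhad et al.~\cite{BDHKS19} began the study of this problem with a randomized algorithm that uses $O(\Delta^2)$ colors and $\Ot(n)$ space. The number of colors in this space was lowered to $\Ot(\Delta^{3/2})$ by Saneian and Behnezhad~\cite{SB24} and by Chechik, Mukhtar, and Zhang~\cite{CMZ24}. With $\Ot(n\sqrt\Delta)$ space, randomized algorithms reach $O(\Delta)$ colors~\cite{SB24,GS24}.

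Less is known about deterministic algorithms. Ansari, Saneian, and Zarrabi-Zadeh~\cite{ASZ22} use $O(\Delta^2/s)$ colors in $O(ns)$ space. Ghosh and Stoeckl~\cite{GS24} use $O(\Delta\log^2\Delta)$ colors in $\Ot(n\sqrt\Delta)$ space, given advice that takes exponential time to compute. Chechik, Chen, and Zhang~\cite{CCZ25} use $\Ot(\Delta^{4/3+\delta})$ colors in $\Ot(n)$ space, which is also the best published randomized bound for this space.

All of these results lose at least a constant factor against Vizing's bound, unless they essentially store the graph. Charikar and Liu~\cite{CL21} obtain $(1+o(1))\Delta$ colors in $\Ot(n)$ space, but only when the edges arrive in \emph{random} order. In this paper we reach $(1+o(1))\Delta$ colors in almost-linear space with no randomness, either in the algorithm or in the order.

\subsection{Problem Statement and Our Results}\label{sec:results}

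The algorithm knows $n$ and an upper bound $\Delta$ on the maximum degree, and makes one pass over the edges in an arbitrary order. It may hold an edge for a while before it outputs the color of that edge. Our main result is as follows.

\begin{mdframed}
\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there is a deterministic polynomial-time one-pass algorithm that edge colors any simple graph with at most $\max\{\Delta+1,(1+\eps)\Delta\}$ colors, using
\[
n\cdot 2^{O\left(\sqrt{\log\Delta\,\cdot\,\log(\eps^{-1}\log n)}\right)}\cdot(\eps^{-1}\log n)^{O(1)}
\]
words of space.
\end{theorem}
\end{mdframed}

For $\eps=1/\log n$ the space is $n^{1+o(1)}$. This is optimal up to the $n^{o(1)}$ factor, since $\Omega(n)$ bits are needed in the worst case even for $2\Delta-1$ colors and with randomization~\cite{CMNS24}.

\paragraph{Deterministic Algorithm.} The usual way to save memory in this problem is to give each vertex a private random shift or permutation of the palette~\cite{SB24,GS24}. An adversary who knows these choices can select neighbors whose choices collide. Earlier derandomizations~\cite{GS24,CCZ25} answer this by coloring only a fraction of the edges and recursing on the rest with new colors. We cannot afford that, because the remaining edges may still have maximum degree $\Delta$. Our algorithm places every edge on the first attempt. It needs no advice, and it is correct even if the stream depends on the colors output so far.

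\paragraph{Online Implementation.} An \emph{online} algorithm must color each edge when it arrives. The greedy algorithm does so with $2\Delta-1$ colors, and this is optimal when $\Delta$ is small compared with $\log n$~\cite{BMN92}. Blikstad, Svensson, Vintan, and Wajc showed that $(1+o(1))\Delta$ colors suffice for $\Delta=\omega(\log n)$, first with randomization~\cite{BSVW24} and then without it~\cite{BSVW25}. These algorithms keep $\Omega(n\Delta)$ bits. Ghosh and Stoeckl~\cite{GS24} raised the question of how much memory online edge coloring needs. We show that almost-linear memory costs nothing in the competitive ratio.

\begin{theorem}\label{thm:online}
Fix $\eps\in(0,1]$. Within the space bound of Theorem~\ref{thm:main}, a simple graph can be edge colored deterministically and online
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item with $(2+\eps)\Delta$ colors in polynomial time, and
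\item with $(1+\eps)\Delta$ colors in exponential time, if $\Delta\ge C_\eps\log n$ for a constant $C_\eps$.
\end{enumerate}
\end{theorem}

\paragraph{Multigraphs and Semi-Streaming Space.} If the constant in front of $\Delta$ is not a concern, we can allow parallel edges and trade colors for space.

\begin{theorem}\label{thm:multi}
Fix $\delta\in(0,1]$. A multigraph can be edge colored deterministically, online, and in polynomial time
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item with $O(\Delta)$ colors in $\Ot(n\Delta^\delta)$ space, and
\item with $O(\Delta^{1+\delta})$ colors in $\Ot(n)$ space.
\end{enumerate}
\end{theorem}

Part (i) improves both the colors and the space of the deterministic algorithm of~\cite{GS24}. Part (ii) lowers the exponent $4/3$ of~\cite{CCZ25} to $1$. Our theorems do not give $O(\Delta)$ colors and $\Ot(n)$ space at the same time. Also, the powers of $\log n$ in our bounds are large, and we have not tried to reduce them.

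\subsection{Overview of Our Techniques}\label{sec:techniques}

Our approach resembles the dynamic maximal independent set algorithm of Assadi, Onak, Schieber, and Solomon~\cite{AOSS18}. That algorithm sorts vertices into degree classes and makes the low-degree endpoint of an edge do the work of coordination. It acts on information that it knows to be inexact. The resulting violations involve only a few vertices, and their cost is charged to progress made elsewhere. We use no lemma from~\cite{AOSS18}, but our algorithm has similar features, with memory in the role of update time.

\paragraph{Splitting the Stream.} We cut the stream into $b$ \emph{windows} and the palette into $B$ \emph{blocks}, and send every edge to a block. Each vertex may use a given block in one window only. When that window ends, the vertex forgets which colors of the block it has used and treats all of them as taken. The pairs (vertex, block) that are active in a window form a new graph of degree about $\Delta/B$, which we color recursively. If each window activates only polylogarithmically many blocks per vertex on average, then each step of the recursion multiplies the space by a polylogarithmic factor and divides the degree by at least $b$. Choosing $b\approx 2^{\sqrt{\log\Delta\log\log n}}$ gives Theorem~\ref{thm:main}.

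\paragraph{Low Degrees Adapt to High Degrees.} The two endpoints of an edge must have a common active block, although a typical vertex activates only a tiny fraction of the blocks. We sort vertices into levels by their degree in the current window and give each level a public pool of places in the palette. For an edge between two levels, the higher endpoint reserves room throughout its pool. The lower endpoint reserves room in a small sample of the \emph{same} pool. Reserved room that is left unused is charged to the edges that raised the vertex to its level.

\paragraph{Avoiding Randomness.} Two things can go wrong. First, a vertex may run out of room in the pool. We prevent this by choosing the pools at the start of each window so that they suit every pair of vertices, and a quadratic potential shows that this remains possible. Second, the adversary may pick neighbors whose samples crowd into a few blocks. We take the samples from an extractor, so that this is possible for only a few neighbors of each vertex. For those neighbors we ignore the capacity of the blocks, and the violation is too small to matter.

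\paragraph{Earlier Ideas That We Use.} The closest work is~\cite{CCZ25}. It classifies edges by the degrees of their endpoints in a batch, arranges batches and palettes in a hierarchy, remembers used palettes instead of used colors, and derandomizes with expanders. Its hierarchy serves the high-degree side only and loses a factor equal to the degree on the other side, which leads to the exponent $4/3$. Our recursion serves both sides. Private orderings of the palette with counters come from~\cite{SB24,GS24}, and the vertex contraction in Theorem~\ref{thm:multi}(ii) is from~\cite{GS24}. Recursive degree splitting is standard in edge coloring; see, e.g.,~\cite{Christiansen24}. Our bound on the number of overloaded blocks follows the usual argument for online matching in extractors~\cite{MRS11}.

\paragraph{Organization.} Section~\ref{sec:prelim} collects notation and tools. Section~\ref{sec:warmup} shows reservation and charging in a simple case. Section~\ref{sec:main} proves Theorem~\ref{thm:main}, and Section~\ref{sec:online} proves Theorems~\ref{thm:online} and~\ref{thm:multi}.

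\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} We write $[k]=\{1,\dots,k\}$, and $\log$ has base two. A word has $O(\log(n\Delta))$ bits, and $\Ot$ hides powers of $\log(n\Delta)$. Multigraphs have no loops, and their \emph{multiplicity} is the largest number of parallel edges. Inside the recursion we write $N$ for the number of vertices and $D$ for the degree bound. A stored simple graph can be colored with $D+1$ colors in polynomial time and $O(ND)$ words~\cite{MG92}. The online greedy algorithm colors a multigraph with $2D-1$ colors in $O(ND)$ words.

\paragraph{Balanced Choices.} We use the method of pessimistic estimators~\cite{Raghavan88} in the following form. The proof is in Appendix~\ref{app:tools}.

\begin{fact}\label{fact:round}
Let $\gamma\in(0,1]$, and let there be $J$ counters and a known bound on the number of steps. Each step offers a nonempty set of options, and each option adds a value in $[0,1]$ to each counter. For each counter $i$, the step also gives a number $p_i$ that is at least the average of this value over the options. Let $X_i$ be the value of counter $i$, and let $P_i$ be the sum of its numbers $p_i$ so far. One can choose the options online and deterministically so that at all times
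\[
X_i\le(1+\gamma)P_i+(2/\gamma)\ln(2J)\qquad\text{for all } i.
\]
Given access to these quantities, a step takes polynomial time and polylogarithmic extra space.
\end{fact}

\paragraph{Samplers.} A function $\Ext:\{0,1\}^a\times\{0,1\}^d\to\{0,1\}^m$ is a \emph{strong $(\kappa,\xi)$-extractor} if $(Y,\Ext(X,Y))$ is within statistical distance $\xi$ of uniform whenever $X$ has min-entropy at least $\kappa$ and $Y$ is uniform and independent of $X$. Guruswami, Umans, and Vadhan~\cite{GUV09} construct such functions, computable in polynomial time, with $m=\lfloor\kappa/2\rfloor$ and $d\le c_0\log(a/\xi)$, whenever $c_0\log(a/\xi)\le\kappa\le a$. Here $c_0$ is an absolute constant.

\begin{fact}\label{fact:sampler}
There is an integer constant $c_1\ge8$ with the following property. Let $z$ and $b$ be powers of two with $z^{c_1}\le b\le2^{z/2}$ and $z\ge2$, and let $k=z^{c_1}$. For $0\le m\le\log b$ there is a function $\Ext_m:\{0,1\}^z\times[k]\to\{0,\dots,2^m-1\}$, computable in time $z^{O(1)}$, such that for every $f:[k]\times\{0,\dots,2^m-1\}\to[0,1]$ with mean $\bar f$, fewer than $b^2$ strings $v$ satisfy
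\[
\frac1k\sum_{j\in[k]}f(j,\Ext_m(v,j))>\bar f+z^{-2}.
\]
\end{fact}

\begin{proof}
Take the extractor above with $a=z$, $\kappa=2\log b$ and $\xi=z^{-2}$. Pad its seed to $\log k$ bits and keep the first $m$ output bits. The uniform distribution on $b^2$ violating strings would contradict the extractor property.
\end{proof}

\paragraph{Slices.} We also need to give every vertex its own partition of a fixed set, so that the partitions of different vertices are almost independent. The following construction from Reed--Solomon codes is proved in Appendix~\ref{app:tools}.

\begin{fact}\label{fact:slices}
Let $z\ge2$ be a power of two, $Q=z^8$ and $g=z^{114}$. There is a set $\Omega$ of size $g$ and, for each $v\in\{0,1\}^z$, a partition of $\Omega$ into $Q$ \emph{slices} of size $g/Q$, computable in time $z^{O(1)}$, such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item For $u\ne v$, every slice of $u$ meets every slice of $v$ in at least $(1-1/z)g/Q^2$ and at most $2g/Q^2$ elements.
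\item For every $T\subseteq\Omega$, fewer than $2z^{36}$ strings $v$ have a slice $S$ with $|S\cap T|>|T|/Q+z^{-2}g/Q^2$.
\end{enumerate}
\end{fact}

\section{Warm-Up: A Simple Algorithm for Heavily Repeated Edges}\label{sec:warmup}

We begin with a case in which reserving colors is easy. If two vertices are joined by many parallel edges, they can reserve a whole interval of colors for these edges and remember only the name of the interval. The last interval may be left almost empty, but the earlier edges between the two vertices pay for it. We will use this algorithm in Section~\ref{sec:online}.

\begin{lemma}\label{lem:filter}
Let $1\le\kappa\le D$ be integers. There is a deterministic online algorithm with $O(N\kappa)$ words that, given an $N$-vertex multigraph of maximum degree at most $D$, properly colors some of the edges with at most $4D$ colors and passes on the others. The edges passed on form a multigraph of multiplicity at most $4D/\kappa$.
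\end{lemma}

\begin{proof}
Let $m=\lceil D/\kappa\rceil\le2D/\kappa$. Each vertex $u$ keeps a Misra--Gries summary~\cite{MG82} with $\kappa$ counters. For each $v$, the summary estimates the number of copies of $uv$ passed on so far. The estimate is never too large, and it is too small by at most $D/\kappa$. We pass on copies of $uv$, where $u<v$, until the estimate at $u$ first reaches $m$. From then on the pair is \emph{heavy}. So at most $(m-1)+D/\kappa+1\le 2m\le 4D/\kappa$ copies are passed on.

The later copies of a heavy pair are cut into \emph{bundles} of $m$ consecutive copies, the last of which may be incomplete. A heavy pair with $x$ copies in total has passed on at least $m$ of them, so it has at most $\lceil(x-m)/m\rceil\le x/m$ bundles. Hence each vertex lies in at most $D/m\le\kappa$ heavy pairs and at most $\kappa$ bundles, and we can store them all. A new bundle takes a label in $[2\kappa]$ that no other bundle at its endpoints has. Its $i$-th edge gets the color $(\text{label},i)$. This coloring is proper and has at most $2\kappa m\le4D$ colors.
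\end{proof}

\section{A $(1+\eps)\Delta$-Coloring Streaming Algorithm}\label{sec:main}

Theorem~\ref{thm:main} follows from a lemma that performs one step of the recursion. If an edge $uv$ is sent to block $\beta$, we say that it \emph{uses} the pairs $(u,\beta)$ and $(v,\beta)$.

\begin{lemma}[Splitter]\label{lem:split}
There is an integer constant $c\ge6$ such that for all powers of two $z\ge c$ and $b\ge z^c$ there is an integer $B$ with $2b\le B\le b^2$ and the following property. Let $N,D\le2^z$ and $\mu\ge1$ be integers with $D\ge\mu b^c$. Consider a stream of edges of an $N$-vertex multigraph with maximum degree at most $D$ and multiplicity at most $\mu$, cut into \emph{windows} of $\lceil ND/(2b)\rceil$ consecutive edges. A deterministic polynomial-time online algorithm with $O(Nb^2)$ words sends each edge to one of $B$ \emph{blocks}, so that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
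\item each pair $(v,\beta)$ is used in at most one window;
\item each pair is used by at most $(1+c/z)D/B$ edges;
\item at most $z^cN$ pairs are used in any one window.
\end{enumerate}
\end{lemma}

We derive the theorem before proving the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $z$ be the least power of two with $z\ge(4c/\eps)\log(2n\Delta)$. Let $b$ be the least power of two with $b\ge\max\{z^c,2^{\sqrt{\log\Delta\log z}}\}$. Put $N_0=n$, $D_0=\Delta$, and
\[
N_{i+1}=z^cN_i,\qquad D_{i+1}=\lfloor(1+c/z)D_i/B\rfloor .
\]
Let $t$ be the first index with $D_t<b^c$. We have $D_{i+1}\le D_i/b$, and if $t\ge1$ then $D_t\ge b^{c-2}\ge z^2$. Hence $b^t\le\Delta$. It follows that for all $i\le t$,
\begin{equation}\label{eq:rec}
N_i\le nb^i\le n\Delta\le2^z\qquad\text{and}\qquad B^iD_i\le(1+c/z)^i\Delta\le e^{\eps/4}\Delta .
\end{equation}

An \emph{instance of depth $i$} is a stream of edges of a simple graph on $N_i$ vertices with maximum degree at most $D_i$. The input is the instance of depth $0$. On an instance of depth $i<t$ we run the splitter with $\mu=1$ and create one \emph{child} instance for each window. The vertices of the child are the pairs used in that window, numbered in order of first use. An edge $uv$ that is sent to $\beta$ enters the child as an edge between $(u,\beta)$ and $(v,\beta)$. By (ii) and (iii), the child is an instance of depth $i+1$. The color of $uv$ consists of $\beta$ and the color that the child gives to this edge. An instance of depth $t$ is stored, together with the original names of its edges, and is colored with $D_t+1$ colors when it ends.

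The coloring is proper by induction from depth $t$ upwards. Suppose two edges at $v$ are sent to the same block $\beta$. By (i) they lie in the same window. They therefore share the vertex $(v,\beta)$ in the same child, which gives them different colors.

If $t=0$ we use $\Delta+1$ colors. Otherwise, by~\eqref{eq:rec}, the number of colors is at most
\[
B^t(D_t+1)\le(1+1/z)\,e^{\eps/4}\Delta\le e^{\eps/2}\Delta\le(1+\eps)\Delta .
\]
Only one instance of each depth is in memory at any time. The space is thus
\[
O\Big(\sum_{i<t}N_ib^2+N_tD_t\Big)=O(nz^{ct}b^c).
\]
Since $t\le\log\Delta/\log b\le\sqrt{\log\Delta/\log z}$, this is the stated bound.
\end{proof}

It remains to prove Lemma~\ref{lem:split}. We take $c$ to be large compared with $c_1$ and with all explicit constants below. Note that $b\le D^{1/c}\le2^{z/2}$, so Fact~\ref{fact:sampler} applies. Vertices are identified with strings in $\{0,1\}^z$. There are at most $b$ windows, each with at most $ND/b$ edges. With $k$, $Q$ and $g$ as in Facts~\ref{fact:sampler} and~\ref{fact:slices}, define
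\[
M=\frac{(z+9)\,b}{z^7},\qquad B=kMg,\qquad s=\Big\lceil\frac{D}{bz^2}\Big\rceil,\qquad C=\frac{sQ}{kg}.
\]
Then $M$ is an integer and $2b\le B\le b^2$. The number $C$ is the intended number of edges per pair. Since $CB=sbz(z+9)$, we have
\begin{equation}\label{eq:C}
D/B\le C\le(1+1/z)(1+9/z)\,D/B .
\end{equation}

\subsection{The Data Structure}\label{sec:ds}

The blocks are the triples $(j,r,\omega)\in[k]\times\mathbb{Z}_M\times\Omega$. The $g$ blocks with the same $(j,r)$ form a \emph{row}. Each row is a copy of $\Omega$, so each vertex divides each row into its own $Q$ slices. A vertex reserves blocks one slice at a time, and it does so by buying \emph{tickets}. For each vertex $v$ we store the following.

\begin{mdframed}
\begin{itemize}[itemsep=0pt,leftmargin=*]
\item The degree of $v$ in the current window, and the total size $A_v$ of all tickets it has bought.
\item For each row $R$, the number $\used[v,R]$ of slices that $v$ has reserved in $R$, and a bit that says whether $R$ is \emph{closed} for $v$ in the current window.
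\item For each block $\beta$, the number $\load[v,\beta]$ of edges that use $(v,\beta)$, and a fractional version $\weight[v,\beta]$ of this number.
\item For each type of ticket, the latest ticket of this type that $v$ bought in the current window, with its slices and the number of edges it has served.
\end{itemize}
\end{mdframed}

All counters start at zero. We now define these terms.

\paragraph{Levels and Tickets.} When an edge $uv$ arrives, let $d_x$ be the degree of an endpoint $x$ in the current window, counting this edge. The \emph{level} $\ell_x$ of $x$ is the least integer $\ell\ge0$ with $d_x\le2^\ell D/b$. Levels lie between $0$ and $\log b$, so there are at most $z$ of them. Let $h=\max\{\ell_u,\ell_v\}$. At each endpoint $x$, the edge is \emph{served} by a ticket of \emph{type} $(\ell_x,h)$. A ticket of type $(\ell,h)$ has \emph{size} $2^\ell$, serves up to $2^\ell s$ edges, and expires at the end of the window. A vertex buys a ticket only when it has no valid ticket of the required type with room left.

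\begin{claim}\label{cl:tickets}
A vertex buys at most $z^4$ tickets in one window, and $A_v\le(z^2+6z)b$ at all times. The tickets bought by all vertices in one window have total size at most $3z^2N$.
\end{claim}

\begin{proof}
Fix a window and a vertex whose final degree in it is $d$. The vertex has level $\ell$ for at most $2^\ell D/b\le z^2\cdot2^\ell s$ of its edges. So it buys at most $z^2$ tickets of each of at most $z^2$ types.

Its exhausted tickets have total size at most $d/s\le z^2db/D$. It has at most one other ticket of each type. Its final level $\ell^*$ satisfies $2^{\ell^*}\le1+2db/D$, so these other tickets have total size at most $z\cdot2\cdot2^{\ell^*}\le2z+4zdb/D$. Altogether the size is at most $(z^2+4z)\,db/D+2z$.

Summing over the at most $b$ windows, with $\sum d\le D$, gives the bound on $A_v$. Summing over the vertices in one window, with $\sum d\le2ND/b$, gives $(2z^2+10z)N\le3z^2N$.
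\end{proof}

\paragraph{Positions.} The \emph{pool} of level $h$ is the set of \emph{positions} $(j,i)$ with $j\in[k]$ and $0\le i<2^h$. A ticket of type $(\ell,h)$ bought by $v$ has the positions
\[
\Pos(v,\ell,h)=\big\{(j,i):\ j\in[k],\ 0\le i<2^h,\ \lfloor i/2^\ell\rfloor=\Ext_{h-\ell}(v,j)\big\}.
\]
This set consists of one interval of length $2^\ell$ for each $j$. For $\ell=h$ it is the whole pool. At the start of each window we choose \emph{shifts} $\sigma_1,\dots,\sigma_k\in\mathbb{Z}_M$. During the window, position $(j,i)$ \emph{lies in} row $(j,(i+\sigma_j)\bmod M)$.

The \emph{excess} of $v$ in a row $R$ is
\[
\ex_v(R)=\max\{0,\ \used[v,R]-A_v/M\},
\]
and $\avg_v$ is its average over all $kM$ rows. A row is \emph{closed} for $v$ during a window if $\ex_v(R)>z^7$ at the start of that window.

\begin{mdframed}
\textbf{Algorithm $\mathsf{Buy}(v,\ell,h)$.} Creates a ticket of type $(\ell,h)$ for $v$.
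\begin{enumerate}[itemsep=0pt]
\item Go through the positions in $\Pos(v,\ell,h)$. If the row $R$ of a position is closed for $v$, \emph{skip} the position. Otherwise increase $\used[v,R]$ by one, and let the ticket \emph{hold}, at this position, slice number $\used[v,R]$ of $v$ in $R$.
\item Increase $A_v$ by $2^\ell$.
\end{enumerate}
\end{mdframed}

The first invariant says that a vertex never runs out of slices.

\begin{invariant}\label{inv:excess}
After each purchase, $\ex_v(R)\le2z^7$ and $\used[v,R]\le Q$ for all $v$ and $R$.
\end{invariant}

\begin{proof}
A ticket of size $2^\ell$ has at most $2^\ell/M+1$ positions in any one row, so buying it raises an excess by at most one. The excess in a closed row does not grow during the window. The excess in any other row starts the window at no more than $z^7$ and grows by at most $z^4$, by Claim~\ref{cl:tickets}. This gives the first bound. For the second, Claim~\ref{cl:tickets} and $z\ge18$ give
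\begin{equation}\label{eq:A}
A_v/M\le z^8\cdot\frac{z+6}{z+9}\le z^8-2z^7 ,
\end{equation}
so $\used[v,R]\le A_v/M+2z^7\le z^8=Q$.
\end{proof}

In particular, the slices that a vertex holds at different positions or in different tickets are disjoint.

\paragraph{Choosing the Shifts.} The second invariant says that the positions of \emph{every} vertex are a fair sample of the excesses of \emph{every} vertex.

\begin{invariant}\label{inv:shifts}
At the start of each window, for all vertices $u,v$ (possibly equal) and all types $(\ell,h)$, the average of $\ex_u$ over the rows of the positions in $\Pos(v,\ell,h)$, counted with multiplicity, is at most $\avg_u+2z^4$.
\end{invariant}

\begin{proof}
We choose $\sigma_1,\dots,\sigma_k$ in $k$ steps using Fact~\ref{fact:round}, with $\gamma=z^{-3}/2$ and one counter for each tuple $(u,v,\ell,h)$. Thus $J\le N^2z^2$ and $\ln(2J)\le2z$.

In step $j$ the options are the $M$ values of $\sigma_j$. An option adds to the counter the average of $\ex_u/(2z^7)$ over the $j$-th interval of $\Pos(v,\ell,h)$. This value lies in $[0,1]$ by Invariant~\ref{inv:excess}. Its mean over the options is the average of $\ex_u/(2z^7)$ over the rows $(j,\cdot)$, and we take this as $p_i$. After $k$ steps we have $P_i=k\cdot\avg_u/(2z^7)\le k$. Since $k\ge z^8$,
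\[
\frac{X_i}{k}\le\frac{\avg_u}{2z^7}+\frac{z^{-3}}2+\frac{8z^4}{k}\le\frac{\avg_u}{2z^7}+z^{-3}.
\]
Multiplying by $2z^7$ gives the invariant. These counters are not stored. Each can be recomputed when needed from the excesses and the shifts already chosen.
\end{proof}

Together, the two invariants imply that few positions are ever skipped.

\begin{lemma}\label{lem:closed}
In every window, for all $u$, $v$ and $(\ell,h)$, at most a $3/z$ fraction of the positions in $\Pos(v,\ell,h)$ lie in rows that are closed for $u$.
\end{lemma}

\begin{proof}
Consider the potential $\Phi=\sum_R\ex_u(R)^2$, which is initially zero. Fix a window, and let $\ex_u$ and $\avg_u$ denote the values at its start. Let $a$ be the total size of the tickets that $u$ buys in the window. Let $x(R)$ be the number of positions of these tickets that lie in $R$, including skipped ones, and put $y(R)=x(R)-a/M$. Then $\sum_Rx(R)=ka$ and $\sum_Ry(R)=0$. Also $y(R)\le z^4$, since each ticket contributes at most one to it.

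At the end of the window, the excess in $R$ is at most $\max\{0,\ex_u(R)+y(R)\}$. So $\Phi$ grows by at most $2\sum_R\ex_u(R)y(R)+\sum_Ry(R)^2$. Applying Invariant~\ref{inv:shifts} with $v=u$ to each ticket gives
\[
\sum_R\ex_u(R)\,y(R)=\sum_R\ex_u(R)\,x(R)-ka\cdot\avg_u\le2z^4ka .
\]
Moreover $\sum_Ry(R)^2=\sum_Rx(R)y(R)\le z^4ka$. Hence $\Phi$ grows by at most $5z^4ka$.

Summing over the windows and using~\eqref{eq:A}, at the start of any window we have $\Phi\le5z^4kA_u\le5z^{12}kM$. By Cauchy--Schwarz, $\avg_u\le\sqrt5\,z^6$. By Invariant~\ref{inv:shifts}, the average of $\ex_u$ over $\Pos(v,\ell,h)$ is then at most $\sqrt5\,z^6+2z^4\le3z^6$. A closed row has excess above $z^7$, so Markov's inequality proves the lemma.
\end{proof}

\subsection{The Update Algorithm}\label{sec:update}

Let $e=uv$ be the arriving edge, with $\ell:=\ell_u\le\ell_v=h$. It is served by a ticket of type $(\ell,h)$ at $u$ and a ticket of type $(h,h)$ at $v$. The second ticket has the whole pool, so the \emph{common positions} of the two tickets are the $k2^\ell$ positions in $\Pos(u,\ell,h)$. At each common position that neither ticket skipped, the two tickets hold slices of the same row. The \emph{candidate set} $\Cand(e)$ is the union, over these positions, of the intersection of the two slices. This union is disjoint. Its nominal size is
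\[
I_e=k2^\ell g/Q^2 .
\]
By Lemma~\ref{lem:closed}, each endpoint skips at most a $3/z$ fraction of the common positions. Fact~\ref{fact:slices}(i) then gives
\begin{equation}\label{eq:cand}
(1-7/z)\,I_e\le|\Cand(e)|\le2I_e .
\end{equation}
A block $\beta$ is \emph{full} at a vertex $x$ if $\weight[x,\beta]\ge(1+1/z)C$.

\begin{mdframed}
\textbf{Algorithm $\mathsf{Route}(e)$.} Sends the edge $e=uv$ to a block.
\begin{enumerate}[itemsep=0pt]
\item Compute the levels of $u$ and $v$, buy tickets if needed, and set $L_e=\Cand(e)$.
\item For each $x\in\{u,v\}$: if at most $4I_e/z$ blocks of $\Cand(e)$ are full at $x$, remove them from $L_e$. Otherwise remove nothing on behalf of $x$.
\item For each $\beta\in L_e$, add $1/I_e$ to $\weight[u,\beta]$ and to $\weight[v,\beta]$.
\item Choose $\beta\in L_e$ using Fact~\ref{fact:round} with $\gamma=1/z$, where the counters are the $NB$ loads and option $\beta$ adds one to $\load[u,\beta]$ and to $\load[v,\beta]$. Send $e$ to $\beta$.
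\end{enumerate}
\end{mdframed}

Step 2 deliberately violates the capacities at an endpoint whenever respecting them would remove too many candidates. The following invariant says that this does little harm. Put $E=\mu b^3$.

\begin{invariant}[Core Invariant]\label{inv:core}
Every edge $e$ has $|L_e|\ge(1-15/z)I_e$, and at all times every pair $(x,\beta)$ has $\weight[x,\beta]\le(1+1/z)C+1+E$.
\end{invariant}

We first show that this invariant gives the lemma.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
An edge uses only blocks that are held by its two tickets. A pair $(v,\beta)$ is held by at most one ticket, and that ticket belongs to one window. This proves (i). A ticket of size $2^\ell$ holds at most $2^\ell kg/Q$ blocks. By Claim~\ref{cl:tickets}, at most $3z^2kgN/Q\le z^cN$ pairs are held in a window. This proves (iii).

For (ii), consider step 4. For an endpoint $x$ and $\beta\in L_e$, the average increase of $\load[x,\beta]$ over the options is $1/|L_e|$. We supply the upper bound $p_i=1/((1-15/z)I_e)$ for these counters, and $p_i=0$ for all others. Then $P_i=\weight[x,\beta]/(1-15/z)$. As $\ln(2NB)\le2z$, Fact~\ref{fact:round} gives
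\[
\load[x,\beta]\le\frac{1+1/z}{1-15/z}\Big((1+1/z)C+1+E\Big)+4z^2 .
\]
By~\eqref{eq:C}, $C\ge D/B\ge\mu b^{c-2}\ge\mu b^4$, so both $1+E$ and $4z^2$ are at most $C/z$. The load is therefore at most $(1+O(1/z))C$, with an absolute hidden constant. By~\eqref{eq:C} again, it is at most $(1+c/z)D/B$.

Each vertex stores $O(B)$ counters and at most $z^2$ tickets with at most $kb$ positions each. This is $O(b^2)$ words. Each weight fits in $O(1)$ words, because every $I_e$ divides $kbg$. All steps take polynomial time.
\end{proof}

We now prove Invariant~\ref{inv:core}. Its first part is immediate from~\eqref{eq:cand}, since step 2 removes at most $8I_e/z$ blocks. For the second part, fix a vertex $x$ and a ticket $\tau$ of $x$, of type $(\ell,h)$. Let $n_\tau=k2^\ell g/Q$ be the number of blocks that $\tau$ would hold if it skipped no position. The ticket serves at most $2^\ell s=Cn_\tau$ edges.

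\subsubsection{Few Edges Are Exceptional}

Let $T$ be a set of blocks held by $\tau$. An edge $e$ served by $\tau$ is \emph{exceptional for $T$} if
\[
\frac{|\Cand(e)\cap T|}{I_e}>\frac{|T|}{n_\tau}+\frac2{z^2}.
\]

\begin{lemma}\label{lem:exceptional}
For every such $T$, at most $E$ edges are exceptional.
\end{lemma}

\begin{proof}
For a position $\pi$ of $\tau$, let $T_\pi$ be the part of $T$ in the slice that $\tau$ holds at $\pi$, viewed as a subset of $\Omega$. Put $T_\pi=\emptyset$ if $\pi$ was skipped. Let $f(\pi)=|T_\pi|/(g/Q)\in[0,1]$. The average of $f$ over the positions of $\tau$ is $|T|/n_\tau$.

We discard every vertex that has a slice $S$ with $|S\cap T_\pi|>|T_\pi|/Q+z^{-2}g/Q^2$ for some $\pi$. By Fact~\ref{fact:slices}(ii), this discards at most $2z^{36}kb$ vertices. Let $e=xy$ be served by $\tau$, where $y$ is not discarded. Each common position $\pi$ of $e$ contributes at most $(f(\pi)+z^{-2})\,g/Q^2$ blocks to $\Cand(e)\cap T$. Therefore
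\begin{equation}\label{eq:avg}
\frac{|\Cand(e)\cap T|}{I_e}\le\big(\text{average of $f$ over the common positions of $e$}\big)+z^{-2}.
\end{equation}

\smallskip\noindent
\emph{\textbf{Case 1:} the level of $y$ is $h$.} The common positions are all the positions of $\tau$. The average in~\eqref{eq:avg} is then exactly $|T|/n_\tau$, so $e$ is not exceptional.

\smallskip\noindent
\emph{\textbf{Case 2:} the level of $y$ is some $\ell'<h$.} Then $\ell=h$, so $\tau$ has the whole pool, and the common positions are $\Pos(y,\ell',h)$. For $j\in[k]$ and $0\le a<2^{h-\ell'}$, let $f_{\ell'}(j,a)$ be the average of $f(j,i)$ over the $i$ with $\lfloor i/2^{\ell'}\rfloor=a$. The mean of $f_{\ell'}$ is $|T|/n_\tau$, and the average in~\eqref{eq:avg} equals $\frac1k\sum_jf_{\ell'}(j,\Ext_{h-\ell'}(y,j))$. By Fact~\ref{fact:sampler}, this is at most $|T|/n_\tau+z^{-2}$ for all but $b^2$ vertices $y$. We discard those vertices as well, for each of the at most $z$ values of $\ell'$. If $y$ is not discarded, then $e$ is not exceptional.

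\smallskip
In total we discarded at most $2z^{36}kb+zb^2\le b^3$ vertices. Each is joined to $x$ by at most $\mu$ edges.
\end{proof}

\subsubsection{Few Blocks Become Full}

Lemma~\ref{lem:exceptional} holds for every $T$. We may therefore apply it to the set $T$ of blocks of $\tau$ that are full at $x$ \emph{at the end of the stream}. Let $\theta=|T|/n_\tau$.

Only edges served by $\tau$ add to the weights of these blocks at $x$. An edge $e$ adds at most $|\Cand(e)\cap T|/I_e$ to their sum. This amount is at most $\theta+2z^{-2}$ if $e$ is not exceptional, and it is at most $2$ in any case, by~\eqref{eq:cand}. Hence
\[
(1+1/z)\,C\cdot\theta n_\tau\le\sum_{\beta\in T}\weight[x,\beta]\le Cn_\tau(\theta+2z^{-2})+2E .
\]
We have $Cn_\tau\ge s\ge\mu b^{c-1}/z^2\ge2z^2E$. Dividing by $Cn_\tau$ gives $\theta/z\le3z^{-2}$, that is, $\theta\le3/z$.

Now let $e$ be an edge served by $\tau$ that is not exceptional for $T$. Then $|\Cand(e)\cap T|\le(3/z+2/z^2)I_e\le4I_e/z$. Weights never decrease, so the blocks of $\tau$ that are full at $x$ when $e$ arrives all belong to $T$. Step 2 therefore removes them from $L_e$.

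It follows that once a block of $\tau$ is full at $x$, only exceptional edges add to its weight at $x$. There are at most $E$ of them. Every edge adds at most one, so the weight never exceeds $(1+1/z)C+1+E$. A pair that is held by no ticket has weight zero. This proves Invariant~\ref{inv:core}, and with it Lemma~\ref{lem:split} and Theorem~\ref{thm:main}.

\section{Edge Coloring in the Online Setting}\label{sec:online}

The splitter decides on each edge when it arrives. The algorithm of Theorem~\ref{thm:main} thus delays edges only in the instances of depth $t$. In this section we replace that last step by an online one.

\subsection{Simple Graphs}

We use the deterministic $(1+o(1))\Delta$ bound of Blikstad, Svensson, Vintan, and Wajc for $\Delta=\omega(\log n)$, in the following form.

\begin{fact}[\cite{BSVW25}]\label{fact:bsvw}
For every $\eta>0$ there is a constant $K_\eta$ such that, whenever $D\ge K_\eta\log N$, some deterministic online algorithm colors every simple $N$-vertex graph of maximum degree at most $D$ with at most $(1+\eta)D$ colors.
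\end{fact}

This statement says nothing about memory, so we add a general observation.

\begin{claim}\label{cl:game}
The algorithm in Fact~\ref{fact:bsvw} can be taken to use $O(ND)$ words and exponential time.
\end{claim}

\begin{proof}
Fix the palette. Call a properly colored graph of maximum degree at most $D$ \emph{safe} if, for every new edge that keeps the graph simple and its degrees at most $D$, some proper color for that edge gives a safe graph. This is a recursion of depth at most $ND/2$. By Fact~\ref{fact:bsvw}, the empty graph is safe. A depth-first search decides whether a graph is safe, using a stack of at most $ND/2$ colored edges. The algorithm stores the colored graph and always picks a color that keeps it safe.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:online}]
We use the recursion from the proof of Theorem~\ref{thm:main}. For (i), we color the instances of depth $t$ greedily. By~\eqref{eq:rec}, the number of colors is at most $2B^tD_t\le2e^{\eps/4}\Delta\le(2+\eps)\Delta$.

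For (ii), let $C_\eps=K_{\eps/4}$, and increase $z$ if necessary so that $z\ge C_\eps$. Then $D_t\ge C_\eps\log N_t$. For $t=0$ this is the hypothesis, and for $t\ge1$ it holds because $D_t\ge z^2$ and $\log N_t\le z$. We color the instances of depth $t$ by Claim~\ref{cl:game} with $\eta=\eps/4$. The number of colors is at most $(1+\eps/4)e^{\eps/4}\Delta\le(1+\eps)\Delta$.

In both cases the last step takes $O(N_tD_t)$ words, as it did before.
\end{proof}

\subsection{Multigraphs}

The splitter tolerates multiplicity up to $D/b^c$. The algorithm of Section~\ref{sec:warmup} removes the parallel edges beyond this threshold.

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
For (i), define $z$, $N_i$ and $D_i$ as in the proof of Theorem~\ref{thm:main} with $\eps=1$, but let $b$ be the least power of two with $b\ge\max\{z^c,\Delta^{\delta/c}\}$. Put $\kappa=4b^c$, and let $t$ be the first index with $D_t<\kappa$. As before, $b^t\le\Delta$ and~\eqref{eq:rec} holds. In particular $t\le c/\delta$.

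Instances may now be multigraphs. On an instance of depth $i<t$ we first apply Lemma~\ref{lem:filter}, with a palette of $4D_i$ colors set aside for it. The edges that it passes on have multiplicity at most $\mu=\lfloor D_i/b^c\rfloor$. We give them to the splitter and recurse as before. Instances of depth $t$ are colored greedily. The induction in the proof of Theorem~\ref{thm:main} shows that the coloring is proper. The number of colors is at most
\[
\sum_{i\le t}4B^iD_i\le4e^{1/4}(t+1)\Delta=O(\Delta),
\]
and the space is $O(nz^{ct}b^c)=\Ot(n\Delta^\delta)$.

For (ii) we contract vertices, following~\cite{GS24}. Let $r=\min\{n,\lceil\Delta^\delta\rceil\}$, and divide the vertices into $\lceil n/r\rceil$ groups of at most $r$ consecutive vertices. Each group numbers its internal edges in order of arrival. These numbers serve as colors from a separate palette of size $r\Delta$. If $r=n$, there are no other edges.

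Otherwise, the remaining edges form a multigraph on the groups with maximum degree at most $r\Delta\le2\Delta^2$. A proper coloring of this multigraph is also proper for the original edges. Part (i) with exponent $\delta/2$ colors it with $O(r\Delta)=O(\Delta^{1+\delta})$ colors in space $\Ot(\lceil n/r\rceil\cdot\Delta^\delta)=\Ot(n)$.
\end{proof}

\appendix

\section{Proofs of the Standard Tools}\label{app:tools}

\begin{proof}[Proof of Fact~\ref{fact:round}]
Let $\Psi=\sum_i(1+\gamma)^{X_i}e^{-\gamma P_i}$, which initially equals $J$. For $x\in[0,1]$ we have $(1+\gamma)^x\le1+\gamma x$. So, on average over the options of a step, the $i$-th term is multiplied by at most $(1+\gamma p_i)e^{-\gamma p_i}\le1$. Hence some option does not increase $\Psi$.

Let $H$ be the bound on the number of steps. We evaluate $\Psi$ for each option to within an additive error of $1/(2H)$, and choose the option with the least computed value. Then $\Psi$ grows by at most $1/H$ per step, so $\Psi\le J+1\le2J$ throughout. Every term that we evaluate is at most $4J$, so $O(\log(JH))$ bits of precision suffice.

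The bound $\Psi\le2J$ gives $X_i\ln(1+\gamma)\le\gamma P_i+\ln(2J)$. The fact follows from $\ln(1+\gamma)\ge\gamma/(1+\gamma)\ge\gamma/2$.
\end{proof}

\begin{proof}[Proof of Fact~\ref{fact:slices}]
Let $\mathbb{F}$ be the field with $z^{38}$ elements, and let $\Omega=\mathbb{F}^3$. Fix a map $\phi:\mathbb{F}\to[Q]$ whose fibers have equal size. Let $p_v$ be the polynomial of degree less than $z$ whose coefficients are the bits of $v$. The slices of $v$ are the fibers of the map
\[
(\omega_1,\omega_2,\omega_3)\mapsto\phi\big(p_v(\omega_1)\,\omega_2+\omega_3\big).
\]
Each has size $g/Q$.

Let $u\ne v$. The polynomials $p_u$ and $p_v$ agree on less than an $\eta:=z^{-37}$ fraction of $\mathbb{F}$. For every other $\omega_1$, the map $(\omega_2,\omega_3)\mapsto(p_u(\omega_1)\omega_2+\omega_3,\ p_v(\omega_1)\omega_2+\omega_3)$ is a bijection of $\mathbb{F}^2$. So the intersection of a slice of $u$ with a slice of $v$ has density between $(1-\eta)/Q^2$ and $1/Q^2+\eta$ in $\Omega$. This gives (i).

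For (ii), let $\alpha=z^{-2}/Q^2=z^{-18}$. Suppose that $m\ge1$ distinct strings have slices $S_1,\dots,S_m$ with $|S_i\cap T|>|T|/Q+\alpha g$. Consider $Y=\sum_i(\mathbf 1_{S_i}-1/Q)$ as a random variable on a uniform point of $\Omega$. Then $\mathbb{E}[Y\mathbf 1_T]>m\alpha$, and the density bound above gives $\mathbb{E}[Y^2]\le m+m^2\eta$. By Cauchy--Schwarz, $m^2\alpha^2<m+m^2\eta$. Since $\eta\le\alpha^2/2$, we get $m<2/\alpha^2=2z^{36}$.
\end{proof}

\end{document}
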